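\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Pos}{\mathrm{PosSLP}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\pay}{\mathrm{pay}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The Complexity of Recursive Concurrent Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the complexity of termination in single-exit Recursive Concurrent Stochastic Games (1-RCSGs) up to nondeterministic polynomial-time reductions. The qualitative and quantitative termination problems are in $\NP^{\Pos}\cap\coNP^{\Pos}$, where PosSLP is the problem of testing the sign of an integer given by an arithmetic circuit. Earlier upper bounds required the existential theory of the reals. The key fact is that circuits of polynomial size approximate the values to exponentially many bits, however degenerate the game is.

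We then consider approximation. For finite concurrent games, with reachability or limit-average payoffs, we approximate the values in deterministic polynomial time; the previous bound was TFNP. For 1-RCSGs, we show that it is PosSLP-hard even to distinguish value $1$ from value close to $0$.
\end{abstract}

\section{Introduction}

Etessami and Yannakakis \cite{EY08} introduced Recursive Concurrent Stochastic Games. Such a game consists of finite-state components that can call each other, and at each step two players choose their moves simultaneously. If every component has one exit, we have a 1-RCSG. This is the game version of a multi-type branching process, with termination in the role of extinction.

They showed that three problems about the termination value are in PSPACE: whether it is $1$ (the \emph{qualitative} problem), how it compares with a given rational (the \emph{quantitative} problem), and its approximation. They showed that the first two are as hard as the square-root sum problem. They asked whether approximation is easier, both for 1-RCSGs and for finite concurrent stochastic games (CSGs).

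Our main result is that the qualitative and quantitative problems for 1-RCSGs are in $\NP^{\Pos}\cap\coNP^{\Pos}$ (Theorem~\ref{thm:main}). The same holds for the exact values of finite games with limit-average payoffs. The proof shows that a Newton-type iteration, given polynomially many bits of advice, reaches exponentially many correct bits in polynomially many steps. No nondegeneracy is assumed: the branching can be critical, and optimal strategies can be non-unique or use doubly exponentially small probabilities.

The approximation question has opposite answers for the two models. For finite games we give a deterministic polynomial-time algorithm (Theorem~\ref{thm:finite}). For 1-RCSGs, any nontrivial approximation is as hard as the qualitative problem, and is PosSLP-hard (Theorem~\ref{thm:lower}).

Thus the termination problems for 1-RCSGs lie in NP, or in any higher level of the polynomial hierarchy, \emph{if and only if} PosSLP does. We do not obtain a deterministic reduction to PosSLP, which remains open.

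\medskip\noindent{\bf Related work.}
The PSPACE bound of \cite{EY08} is a reduction to the existential theory of the reals. Recent preprints of Meiburg \cite{Mei26} and OpenAI \cite{OAI26b} place that theory in the counting hierarchy, at the fourth level in \cite{Mei26}. For finite reachability and limit-average games, Asadi and Chatterjee \cite{AC26} show that the exact problem is in $\exists\R\cap\text{co-}\exists\R$ and is PosSLP-hard. The class $\NP^{\Pos}$ is contained in $\exists\R$ and is not known to equal it. Meiburg also shows $\Pos\in\mathrm{BPP}^{\PP}$. Given this, our bound reaches the second level $\PP^{\PP}$, because $\NP^{\mathrm{BPP}}\subseteq\mathrm{MA}\subseteq\PP$ relativizes.

Approximation for finite games was placed in TFNP[NP] in \cite{FM13,BIT24}, and in TFNP in \cite{AC26}. We use the sparse number representation of \cite{AC26}. Our algorithm builds on OpenAI's polynomial-time method for $\ell_\infty$-contractions \cite{OAI26a}, as presented by Fearnley \cite{Fea26}. That result covers games whose discount is written in binary, whereas undiscounted games require a doubly exponentially small discount. For turn-based 1-exit games, approximation is in FNP \cite{ESY20}. For the concurrent case, Etessami, Martinov, Stewart and Yannakakis \cite{EMSY19} ask whether approximation is square-root-sum-hard. We show that it is.

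Newton's method with exact arithmetic was used for square-root sums in \cite{Tiw92,ABKM09}, and for branching processes without players in \cite{ESY17}. Linearizing a game by fixing both strategies goes back to \cite{PA69}. Our product formula for the error is the one familiar from two-sided Rayleigh quotient iteration; see \cite{AO21} for the link between stochastic games and eigenvalue problems. Control of relative perturbations through spanning forests appears in \cite{Sol03,FM13}.

Section 2 fixes notation, and Section 3 puts the equations in a uniform form. Section 4 proves the main upper bound. Section 5 treats approximation for finite games, and Section 6 gives the lower bounds.

\section{Basics}

We write $\Val(A)$ for the value of the matrix game $A$, in which the row player maximizes. The all-ones matrix is $J$, and $\|\cdot\|$ is the maximum norm. The function $\Val$ is monotone, $\Val(cA+c'J)=c\Val(A)+c'$ for $c\ge0$, and $\Val(-A^T)=-\Val(A)$.

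We use 1-RCSGs only through their equations. By \cite[Section 3]{EY08}, a 1-RCSG gives, in polynomial time, a system $x=P(x)$ with one variable per vertex, whose least fixed point in $[0,1]^n$ is the vector $q^*$ of termination values. Each equation has one of the forms
\[
x_u=c_0+\sum_v c_vx_v,\qquad x_u=x_vx_w,\qquad x_u=\Val(X_u).
\]
Here the $c$'s are nonnegative rationals with sum at most $1$, and the entries of $X_u$ are variables. Conversely, every such system arises from a 1-RCSG, up to copies of variables. For a product, $u$ moves to a call port of a new box, the corresponding entry moves to $v$, and the return port moves to $w$. Finite CSGs are the systems without products.

A finite \emph{limit-average} game has rational reward matrices $r_u$ with entries in $[0,1]$, and rational transition matrices $Q_{uv}\ge0$ with $\sum_vQ_{uv}=J$. For $0<\lambda<1$, the system
\begin{equation}\label{eq:disc}
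x_u=\Val\Big(\lambda r_u+(1-\lambda)\sum_vQ_{uv}x_v\Big)
\end{equation}
has a unique solution \cite{Sha53}. As $\lambda\to0$, it tends to the value of the game \cite{MN81}.

A \emph{circuit} is a straight-line program that starts from $1$ and uses $+,-,\times,/$. PosSLP asks whether a division-free circuit computes a positive integer \cite{ABKM09}. By keeping numerators and denominators separately, a PosSLP oracle can detect division by zero and compare the outputs of circuits. The number $2^e$ has a circuit of size $O(\log(|e|+2))$.

The next fact follows from quantifier elimination \cite[Theorem 14.16]{BPR06}, which gives degrees and coefficient bit sizes $2^{\mathrm{poly}(s)}$, together with Cauchy's root bound.

\begin{fact}\label{fact:qe}
There is a polynomial $\pi$ with the following property. Let $S\subseteq\R$ be defined by a prenex formula of length $s$, with at most four quantifier blocks and integer polynomials of degree at most four. Then every nonzero boundary point of $S$ has absolute value at least $2^{-2^{\pi(s)}}$.
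\end{fact}

The relation $z=\Val(A)$ is existential, since one can quantify over the optimal strategies. The number $2^{-2^k}$ is defined by $k$ squarings.

\section{Positive minimax equations for 1-RCSGs}

A \emph{positive system} with margin $\lambda>0$ has the form
\[
y_u=\Val(A_u(y)),\qquad A_u(y)=\sum_{v=0}^n y_vB_{uv}\qquad(1\le u\le n),
\]
where $y_0=1$, $B_{uv}\ge0$, $B_{u0}\ge\lambda J$ and $\sum_vB_{uv}\le2J$. We require that it have a solution $y^*\in[0,1]^n$. Necessarily $y^*\ge\lambda\one$.

\begin{lemma}\label{lem:stable}
If $y>0$ and $|\Val(A_u(y))-y_u|\le\eta$ for all $u$, then $\|y-y^*\|\le\eta/\lambda$. In particular, the nonnegative solution is unique.
\end{lemma}
\begin{proof}
For $t\ge1$ we have $A_u(ty)\le tA_u(y)-(t-1)\lambda J$. Suppose $t=\max_vy_v/y^*_v>1$ is attained at $u$. Then $y_u-\eta\le ty^*_u-(t-1)\lambda$, so $t-1\le\eta/\lambda$. Suppose $t=\max_vy^*_v/y_v>1$ is attained at $u$. Then $y^*_u\le t(y_u+\eta)-(t-1)\lambda$, so $1-1/t\le\eta/\lambda$. Hence $|y_v/y_v^*-1|\le\eta/\lambda$ for all $v$.
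\end{proof}

Substitute $y=\one-x$ in the equations of a 1-RCSG. A linear equation remains linear with nonnegative coefficients, and is a $1\times1$ game. For a play vertex, use $1-\Val(X)=\Val((J-X)^T)$. For a product, use
\begin{equation}\label{eq:prod}
1-(1-a)(1-b)=\Val\begin{pmatrix}1&b\\ a&a+b\end{pmatrix}\qquad(0\le a,b\le1).
\end{equation}
Indeed, the row strategy $(b,1-b)$ and the column strategy $(a,1-a)$ both give $a+b-ab$ against every reply. Thus $x=(1-\lambda)P(x)$ becomes a positive system with margin $\lambda$.

By Tarski's theorem and Lemma~\ref{lem:stable}, the map $(1-\lambda)P$ has exactly one fixed point $x^\lambda$ in $[0,1]^n$. Being the least fixed point, $x^\lambda$ is at most $q^*$ and increases as $\lambda$ decreases. Its limit is a fixed point of $P$, so it equals $q^*$.

For a limit-average game, let $x^\lambda$ be the solution of (\ref{eq:disc}). After an affine rescaling of the rewards into $[1/2,1]$, this is a positive system with margin $\lambda/2$. For both models, write $x^0=\lim_{\lambda\to0}x^\lambda$ for the value vector.

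\begin{lemma}\label{lem:gap}
Given a game, a rational $r$, and $k$ in unary, we can compute in polynomial time an integer $K$ in unary such that:
\begin{enumerate}
\item for each $u$, either $x^0_u=r$ or $|x^0_u-r|\ge2^{-2^K}$;
\item $\|x^\lambda-x^0\|\le2^{-2^k}$ for $\lambda=2^{-2^K}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The definition of a limit expresses $z=x^0_u$ by an $\forall\exists\forall$ formula of polynomial length. For (1), apply Fact~\ref{fact:qe} to $\{x^0_u-r\}$. For (2), apply it to $\{\lambda\in(0,1):|x^\lambda_u-x^0_u|>2^{-2^k}\}$. If this set is nonempty, its infimum is a positive boundary point.
\end{proof}

\section{Short circuits and the upper bound}

\begin{theorem}\label{thm:main}
There is a nondeterministic polynomial-time algorithm with a PosSLP oracle that, given a 1-RCSG and $k$ in unary, has an accepting computation, and on every accepting computation outputs a circuit for a vector $x$ with $\|x-q^*\|\le2^{-2^k}$.

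Consequently, the qualitative and quantitative termination problems are in $\NP^{\Pos}\cap\coNP^{\Pos}$. The same statements hold for the values of finite limit-average games.
\end{theorem}

By Lemma~\ref{lem:stable}, an approximation is easy to check. The work is to show that a short circuit for one exists.

\begin{theorem}\label{thm:short}
Consider a positive system with $n$ equations, matrices of size at most $m\times m$, and margin $\lambda\ge2^{-L}$, where $L\ge2$. Suppose each $A_u(y^*)$ has optimal strategies $\sigma^*_u,\tau^*_u$ whose nonzero entries are at least $2^{-L}$. Then any circuit for the entries of the $B_{uv}$ can be extended by $\mathrm{poly}(n,m,\log L,k)$ gates to compute a positive vector $y$ with $\|y-y^*\|\le2^{-2^k}$.
\end{theorem}

We need two lemmas. The first is the only way in which we extend circuits.

\begin{lemma}\label{lem:round}
Let $f_1,\dots,f_s$ be affine functions on $\R^d$ whose coefficients are computed by a circuit, and let $0<\delta<1/2$. Suppose that $|f_j(z^*)|\le\theta_j$ for all $j$, and that all $z^*_i$ and $\theta_j$ are reals in $[2^{-H},2^H]$. Then $\mathrm{poly}(d,s,\log H,\log(1/\delta))$ further gates can compute a point $z$ with $|z_i/z^*_i-1|\le\delta$ and $|f_j(z)|\le2\theta_j$ for all $i,j$.
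\end{lemma}
\begin{proof}
Round each $\theta_j$ up to a power of two $\theta_j'$. Enclose each $z^*_i$ in an interval contained in $[(1-\delta)z_i^*,(1+\delta)z_i^*]$ whose endpoints have $O(\log(1/\delta))$ significant bits. All these numbers have short circuits. The intervals and the inequalities $|f_j|\le\theta'_j$ define a polytope containing $z^*$. A vertex of it solves a nonsingular $d\times d$ subsystem, so Gaussian elimination with suitable pivots computes it.
\end{proof}

The second lemma gives a scaling in which the linear system of every absorbing Markov chain is well conditioned. Let $R_{uv}\ge0$ be rates, for $1\le u\le n$ and $0\le v\le n$, with $R_{u0}>0$. For $\Delta\in\R^n$, extended by $\Delta_0=0$, put
\[
(\Lambda\Delta)_u=\sum_vR_{uv}(\Delta_u-\Delta_v).
\]
The matrix $\Lambda$ is strictly diagonally dominant with nonpositive off-diagonal entries, so $\Lambda^{-1}\ge0$. Put $w_u=1/(\Lambda^{-1})_{uu}$.

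\begin{lemma}\label{lem:chain}
\mbox{}
\begin{enumerate}
\item $R_{u0}\le w_u\le\sum_vR_{uv}$.
\item If $|(\Lambda\Delta)_u|\le e\,w_u$ for all $u$, then $\|\Delta\|\le ne$, and $\sum_vR_{uv}|\Delta_u-\Delta_v|\le2ne\,w_u$ for all $u$.
\item Let $\delta\le1/(20n)$. If each rate is multiplied by a factor in $[(1-\delta)^2,(1+\delta)^2]$, then each $w_u$ changes by a factor of at most $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h^r_v$ be the probability that the chain with these rates, started at $v$, visits $r$ before $0$. Then $\Lambda h^r$ vanishes outside coordinate $r$. Since $h^r_r=1$, it equals $w_r$ at $r$. Thus $w_r=\sum_vR_{rv}(1-h^r_v)$, which gives (1).

In (2), we have $\Delta=\sum_rc_rh^r$ with $|c_r|\le e$. The Markov property gives $h^r_v\ge h^u_vh^r_u$, so $(h^r_u-h^r_v)^+\le1-h^u_v$. Therefore $\sum_vR_{uv}(h^r_u-h^r_v)^+\le w_u$. The negative parts contribute no more than the positive parts, because $(\Lambda h^r)_u\ge0$. Summing over $r$ gives (2).

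For (3), $w_u$ is $\det\Lambda$ divided by a principal minor of order $n-1$. By the directed matrix-tree theorem, these are sums of products of $n$ and of $n-1$ rates, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Delete the rows and columns outside the supports of $\sigma_u^*$ and $\tau_u^*$. By complementary slackness,
\[
\sigma_u^{*T}A_u(y^*)=y^*_u\one^T,\qquad A_u(y^*)\tau_u^*=y^*_u\one .
\]
Put $\kappa=80n$ and $\delta=2^{-20}(nm)^{-2}$. We describe a vector $y$ by its relative error: $y_v=y^*_v(1+\Delta_v)$, with $\Delta_0=0$. Define
\[
\Pi_{uv}=\sigma_u^{*T}B_{uv}\tau_u^*\;\frac{y^*_v}{y^*_u},\qquad
\omega_u(\Delta)=\sum_{v=0}^n\Pi_{uv}|\Delta_u-\Delta_v| .
\]
Then $\sum_v\Pi_{uv}=1$ and $\Pi_{u0}\ge\lambda$.

Let $\Lambda$ be the matrix of the rates $\Pi$, and put $w_u(t)=1/((\Lambda+tI)^{-1})_{uu}$ for $0\le t\le1$. Adding $tI$ adds $t$ to each rate into $0$, so $\lambda+t\le w_u(t)\le2$. The function $w_u$ is continuous, and it is nondecreasing because $(\Lambda+tI)^{-1}$ has derivative $-(\Lambda+tI)^{-2}\le0$.

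We tighten the tolerances along a path, for $0\le s\le1+2^k$. Put $(t(s),e(s))=(1-s,1)$ for $s\le1$, and $(t(s),e(s))=(0,2^{1-s})$ for $s\ge1$. Let
\[
E_u(s)=e(s)\,w_u(t(s)).
\]
This is continuous and nonincreasing, with values in $[\lambda2^{-2^k},2]$. Call $y$ \emph{$s$-accurate} if
\[
\|\Delta\|\le\min(\delta,e(s))\qquad\text{and}\qquad\omega_u(\Delta)\le\kappa\delta E_u(s)\quad\text{for all }u.
\]
Rounding $y^*$ to relative precision $\delta$ gives a $0$-accurate vector with a short circuit, since $w_u(1)\ge1$. We want to reach $s=1+2^k$.

Define the matrices
\[
M_u(y)_{ab}=\sigma^*_{ua}\tau^*_{ub}\Big(\frac{A_u(y)_{ab}}{y_u}-1\Big),\qquad M^*_u=M_u(y^*).
\]
All row and column sums of $M_u^*$ are zero, and
\begin{equation}\label{eq:diff}
(M_u(y)-M^*_u)_{ab}=\sigma^*_{ua}\tau^*_{ub}\sum_v(B_{uv})_{ab}\,\frac{y^*_v}{y^*_u}\,\frac{\Delta_v-\Delta_u}{1+\Delta_u}.
\end{equation}
Let $\gamma_u(E)$ be the maximum of $\min(\nu/E,E/\nu)$ over the nonzero singular values $\nu$ of $M^*_u$. If there are none, let it be $0$.

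\medskip\noindent\emph{Claim.} Suppose a circuit computes an $s$-accurate $y$, and $s'\ge s$ satisfies
\begin{equation}\label{eq:step}
E_u(s')\ge\tfrac12E_u(s)\,\gamma_u(E_u(s))\qquad\text{for all }u.
\end{equation}
Then polynomially many further gates compute an $s'$-accurate $y'$.

\medskip
We first construct approximate strategies. Fix $u$, drop it from the subscripts of matrices and strategies, and write $E=E_u(s)$. By (\ref{eq:diff}), the absolute values of the entries of $M(y)-M^*$ sum to at most $2\kappa\delta E$.

For $\sigma_a=\sigma^*_a(1+\alpha_a)$, consider the linear functions $f_b(\sigma)=(\sigma^T(A(y)-y_uJ))_b$. They satisfy
\[
\tau^*_bf_b(\sigma)/y_u=((\one+\alpha)^TM(y))_b .
\]
At $\sigma=\sigma^*$ the right side has absolute value at most $2\kappa\delta E$, since $\one^TM^*=0$. Lemma~\ref{lem:round} therefore computes $\sigma$ with $\|\alpha\|\le\delta$ and $\|(\one+\alpha)^TM(y)\|\le4\kappa\delta E$. It follows that $\|\alpha^TM^*\|\le8\kappa\delta E$. In the same way, we compute $\tau_b=\tau^*_b(1+\beta_b)$ with $\|\beta\|\le\delta$ and $\|M^*\beta\|\le8\kappa\delta E$.

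Put $c=8\kappa\delta\sqrt m$. The Euclidean norms of $\alpha,\beta$ are at most $c$, and those of $\alpha^TM^*,M^*\beta$ are at most $cE$. So the components of $\alpha$ and $\beta$ along the singular vectors for $\nu$ are at most $c\min(1,E/\nu)$ in absolute value. Summing over the singular values, with multiplicity, gives
\begin{equation}\label{eq:bilinear}
|\alpha^TM^*\beta|\le c^2\sum_\nu\min(\nu,E^2/\nu)\le64\kappa^2m^2\delta^2E\gamma_u(E)\le\delta E_u(s').
\end{equation}

We next construct $y'$. Having computed $\sigma_u,\tau_u$ for every $u$, consider the affine functions
\[
g_u(y')=\sigma_u^T(A_u(y')-y'_uJ)\tau_u .
\]
Let $\tilde\Pi_{uv}=\sigma_u^TB_{uv}\tau_u\,y^*_v/y^*_u$, and let $\tilde\Lambda$ be the matrix of these rates. By (\ref{eq:diff}) and the zero sums of $M^*_u$,
\begin{equation}\label{eq:newton}
g_u(y')/y^*_u=(1+\Delta'_u)\,\alpha_u^TM^*_u\beta_u-(\tilde\Lambda\Delta')_u .
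\end{equation}
In particular, $|g_u(y^*)|\le\delta E_u(s')y^*_u$ by (\ref{eq:bilinear}). Lemma~\ref{lem:round} computes $y'$ with $\|\Delta'\|\le\delta$ and $|g_u(y')|\le2\delta E_u(s')y^*_u$. Then (\ref{eq:newton}) gives $|(\tilde\Lambda\Delta')_u|\le4\delta E_u(s')$.

Write $t'=t(s')$ and $e'=e(s')$. Either $t'=0$, or $e'=1$ and $t'\le w_u(t')$. In both cases $t'\le E_u(s')$. Let $\tilde w_u$ be the weights of $\tilde\Lambda+t'I$. By Lemma~\ref{lem:chain}(3) they are within a factor $2$ of $w_u(t')$, so
\[
|((\tilde\Lambda+t'I)\Delta')_u|\le5\delta E_u(s')\le10\delta e'\tilde w_u .
\]
Lemma~\ref{lem:chain}(2) gives $\|\Delta'\|\le10n\delta e'\le e'$. Since $\Pi\le2\tilde\Pi$, it also gives
\[
\omega_u(\Delta')\le40n\delta e'\tilde w_u\le\kappa\delta E_u(s').
\]
Every use of Lemma~\ref{lem:round} had $H=O(L+2^k+\log(nm))$. This proves the Claim.

\medskip
It remains to count the steps. Always move to the largest $s'$ allowed by (\ref{eq:step}). Unless this is the end of the path, equality holds for some $u$, by continuity. Charge the step to this $u$.

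Let $a=-\log_2E_u(s)$, and let $\mathcal B$ be the set of numbers $-\log_2\nu$ for the nonzero singular values $\nu$ of $M_u^*$. A step charged to $u$ changes $a$ to
\[
a+1+\mathrm{dist}(a,\mathcal B).
\]
No step decreases $a$, and $a$ stays in a range of length $\ell=L+2^k+1$.

The set $\mathcal B$ cuts the line into at most $m+1$ intervals. Consider the steps charged to $u$ that start in one of them. If the nearest point of $\mathcal B$ is its right endpoint, then $a$ leaves the interval for good. If the nearest point is its left endpoint $b$, then $a-b+1$ doubles. The $j$th such doubling increases $a$ by at least $2^{j-1}$, so there are at most $1+\log_2\ell$ of them. Hence there are $O(nm\log\ell)$ steps in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\epsilon=2^{-2^{k+1}}$. By Lemma~\ref{lem:gap}, choose a perturbation that changes the values by at most $\epsilon$. Build a circuit for the resulting positive system. Let $\lambda$ be its margin, and put $\eta=\lambda\epsilon$.

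Guess circuits for a vector $y>0$ and for probability vectors $\sigma_u,\tau_u$. Use the oracle to verify these properties, and that
\[
\sigma_u^TA_u(y)\ge(y_u-\eta)\one^T,\qquad A_u(y)\tau_u\le(y_u+\eta)\one .
\]
If the tests succeed, then $\|y-y^*\|\le\epsilon$ by Lemma~\ref{lem:stable}. Undoing the change of variables gives the required $x$. (For limit-average games, first increase $k$ by one to absorb the rescaling.)

We show that a successful guess exists. Fix the support of some optimal strategy in $A_u(y^*)$. Consider the set of $z>0$ for which an optimal strategy with this support has all its nonzero entries at least $z$. Fact~\ref{fact:qe} bounds the supremum of this set from below. So Theorem~\ref{thm:short} applies with $\log L$ polynomial, and gives a short circuit for $y$ with $\|y-y^*\|\le\eta/3$. Then $|\Val(A_u(y))-y_u|\le\eta$. Optimal strategies in $A_u(y)$ can be taken at vertices of the usual linear programs, so they also have short circuits.

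To compare the value with $r$, choose the error below a quarter of the gap in Lemma~\ref{lem:gap}(1). Every accepting computation then determines whether the value is less than, equal to, or greater than $r$.
\end{proof}

\section{Approximating finite games in polynomial time}

\begin{theorem}\label{thm:finite}
Given a finite CSG or a finite limit-average game, and $b$ in unary, the values can be approximated to within $2^{-b}$ in deterministic polynomial time.
\end{theorem}

A \emph{sparse number} is a sum $\sum_jc_j2^{e_j}$, with the integers $c_j,e_j$ written in binary (cf.\ \cite{AC26}). Two sparse numbers can be added or multiplied in polynomial time. We can also find the sign, and an approximation to any polynomial number of significant bits. For this, split the sorted exponents at all gaps longer than a suitable polynomial, and add up each group exactly. The highest nonzero group dominates.

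We first solve an abstract search problem. Let $U=\{1,\dots,d\}\times\{+,-\}$. For $x\in\R^d$ and $u=(i,\pm)$, put $x_u=\pm x_i$. Let $X_0$ be the set of integers in $[0,2^E)$ with at most $k$ ones in binary. Let $X=X_0\times X_0$, where a pair stands for its difference.

There are hidden numbers $h_u\in X$. Put $s_u(x)=h_u-x_u$, and call $x$ \emph{$t$-good} if $s_u(x)\le t$ for all $u$. Given points $x,y$, an oracle \emph{confirms} exactly one of $(i,+)$ and $(i,-)$ for each $i$, subject to the following rule.
\begin{equation}\label{eq:oracle}
\text{For every $t\ge0$: if $y$ is $t$-good and $s_u(x)\ge t$, then $u$ is confirmed.}
\end{equation}

\begin{proposition}\label{prop:box}
A $0$-good point can be found in time polynomial in $d$, $k$ and $\log E$, using queries with sparse coordinates. If $E$ is polynomial, the coordinates are rationals of polynomial bit size.
\end{proposition}

The betting algorithm below and the plan of its analysis are due to OpenAI \cite{OAI26a}; we follow Fearnley's presentation \cite{Fea26}. Their search over a grid would take time polynomial in $E$. What we add is the implementation over sparse numbers, in time polynomial in $\log E$. We give a full proof.

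\begin{proof}
\emph{The algorithm.} Let $c=1/100$ and $r=4^{21}+1$, and let $D$ be the least odd integer with $(8/7)^D>2d$. A \emph{bet} is a pair $(u,a)\in U\times X$, and its score at $x$ is $a-x_u$. A \emph{bettor} has a sequence of $16$ bets and a \emph{rule}. The rule is either ``default'' or a triple $(i,u,a)$ with $0\le i<D$. Let $\mathcal B$ be the set of all bettors.

A call at depth $j$ receives points $x^0,\dots,x^{j-1}$ and a wealth $W(B)>0$ for each bettor. In this call, a default bettor has threshold $\theta_B=0$. A bettor with rule $(i,u,a)$ and $i<j$ has threshold $\theta_B=a-x^i_u$. All other bettors are inactive and have payoff $0$.

For an active bettor, let $M_B(x)$ be the largest score of its bets, and call the bets attaining it \emph{leading}. Given an oracle answer, define
\[
\pay(B)=\begin{cases}
+1&\text{if $M_B(x)>\theta_B$ and all leading bets are confirmed,}\\
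-1&\text{if $M_B(x)\ge\theta_B$ and some leading bet is not confirmed,}\\
0&\text{otherwise.}
\end{cases}
\]
Call $x$ \emph{$\epsilon$-balanced} if $\sum_BW(B)\pay(B)\le\epsilon\sum_BW(B)$ for all $2^d$ answers.

A call at depth $D$ returns the coordinatewise median of $x^0,\dots,x^{D-1}$, with the wealth unchanged. A call at depth $j<D$ repeats the following round.
\begin{enumerate}
\item Choose an $\epsilon$-balanced point $x^j$.
\item Make a call at depth $j+1$ with wealth $cW$. It returns a point $y$ and a wealth $R$.
\item Query $(x^j,y)$, and replace $W$ by $(1-c)W(1+\pay/2)+R$.
\end{enumerate}
It then returns its wealth and the coordinatewise median of its points $y$.

Inner calls run $r$ rounds. The call at depth $0$ starts with $W=1$ and runs $r_0$ rounds, where $r_0$ is odd and just above $20(1+\ln|\mathcal B|)$. Since $|X_0|\le(E+1)^k$ and $D=O(\log d)$, the total number $N$ of rounds is polynomial. Put $\epsilon=1/N$. By induction, a call containing $N'$ rounds in all multiplies its total wealth by at most $(1+\epsilon)^{N'}$. So every final wealth is at most $\mathrm e\,|\mathcal B|$.

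\medskip\noindent\emph{Correctness.} A \emph{context} for a call at depth $j$ consists of:
\begin{itemize}
\item a number $t\ge0$;
\item an active rule $\rho$ with threshold $t$;
\item weights $\omega(u)\ge4^{\#\{i<j\,:\,s_u(x^i)>t\}}$ with $\sum_u\omega(u)\le2d(7/4)^j$.
\end{itemize}
Let $p$ be $\omega$ normalized to a distribution. Define a measure $\mu$ on bettors, of total mass at most $1$, as follows. The bets are $(u,h_u)$, with the $u$'s drawn independently from $p$. Independently, the rule $\rho$ has weight $1/2$, and the rule $(i,u,h_u)$ has weight $2^{j-i-2}p(u)$ for $j\le i<D$. The \emph{gain} of a round or of a call is $\sum_B\mu(B)\ln(W_{\rm after}(B)/W_{\rm before}(B))$.

We prove the following by downward induction on $j$, for all contexts at once. \emph{If the returned point is not $t$-good, then $j<D$ and the gain of the call is at least $1/20$ times its number of rounds.}

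At depth $D$ we have $\omega(u)<4^{D/2}$. So each $u$ has $s_u(x^i)>t$ for fewer than half of the $i$, and the median is $t$-good.

Now let $j<D$, and consider a round with points $x=x^j$ and $y$. Put $\bar t=\max(t,\max_us_u(y))$. Among the bettors in the support of $\mu$, only those with rule $\rho$ are active. There are three cases.

(a) Suppose $\bar t=t$. By (\ref{eq:oracle}), none of these bettors has a negative payoff. The gain is at least $\ln(1-c)>-0.011$.

(b) Suppose $\bar t>t$ and $p\{u:s_u(x)\ge\bar t\}\ge1/8$. A bettor with rule $\rho$ holds a bet of score at least $\bar t$ with probability at least $1-(7/8)^{16}>7/8$. By (\ref{eq:oracle}), it then has payoff $1$. The gain is at least
\[
\ln(1-c)+\tfrac12\big(\tfrac78\ln\tfrac32+\tfrac18\ln\tfrac12\big)>0.12 .
\]

(c) Suppose $\bar t>t$ and $p\{u:s_u(x)\ge\bar t\}<1/8$. Let $Q$ be the set of $u$ with $s_u(x)<\bar t$ and $p\{v:s_v(x)>s_u(x)\}\le1/4$. The second condition alone holds on mass more than $1/4$, so $p(Q)\ge1/8$.

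Each $u\in Q$ gives a context for the child call. Its level is $t_u=\max(t,s_u(x))$. Its rule is $\rho$ if $t_u=t$, and $(j,u,h_u)$ otherwise. Its weights are those of $\omega$, multiplied by $4$ on $\{v:s_v(x)>t_u\}$. Since $t_u<\bar t$, the point $y$ is not $t_u$-good. By induction, the child has gain at least $r/20$ for the measure $\mu_u$ of this context.

Average $\mu_u$ over $u$ drawn from $p$ conditioned on $Q$, to get $\bar\mu$. Each bet has at most $4$ times its weight under $\mu$, and each rule at most $16$ times. So $\bar\mu\le4^{18}\mu$. Writing $\ln^+=\max(0,\ln)$, we obtain
\[
\sum_B\mu(B)\ln^+\frac{R(B)}{W(B)}\ge4^{-18}\Big(\frac r{20}-\ln\frac1c\Big)\ge1 .
\]
The new wealth is at least $\frac{1-c}2\max(W,R)$. So the gain is at least $1+\ln\frac{1-c}2>0.12$.

If the median of the points $y$ is not $t$-good, then fewer than half of the rounds are in case (a). The average gain per round is then more than $(0.12-0.011)/2>1/20$. This completes the induction.

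At depth $0$, take $t=0$, the default rule, and $\omega=1$. The gain is at most $1+\ln|\mathcal B|<r_0/20$. Hence the output is $0$-good.

\medskip\noindent\emph{Implementation.} The \emph{type} of a bettor consists of all its data except its numbers $a_l\in X$, of which there are at most $17$. There are polynomially many types. Within a type, the payoff depends only on comparisons of the $O(1)$ forms $a_l$ and $a_l-a_{l'}$ with numbers determined by the points.

For each type and form, keep the list of all numbers with which the form has been compared. These lists cut the type into polynomially many \emph{cells}. In a cell, each form equals one listed number or lies in one open interval between consecutive listed numbers. Every wealth function is constant on each cell, with a rational value of polynomial bit size.

We can count, in polynomial time, the bettors of a type that satisfy $O(1)$ comparisons with sparse numbers. Clear the denominators, and move negative terms across so that each comparison is between sums of nonnegative integers. An automaton reads the binary digits, starting from the least significant. It remembers the carries, the state of each comparison, and the number of ones used in each element of $X_0$. It has polynomially many states. The constants have polynomially many ones, and we cross the stretches between them by repeated squaring of the transition matrix. All counts are at most $|X_0|^{34}$. We can therefore compute the wealth of any set described by such comparisons.

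We can also find an unknown integer of $O(E)$ bits that is a signed sum of $O(k)$ powers of two, given comparisons with it. Its binary expansion has $O(k)$ runs of equal digits, and binary search finds the end of each run in turn. Together with counting, this finds any wealth quantile of a form. It also finds a member of each nonempty cell, by fixing its numbers one at a time at their least possible values.

To choose $x^j$, first add quantiles to the lists, so that each open interval holds at most a fraction $\epsilon'$ of the wealth of its type. Then move the wealth of each cell to one representative. For any $x$ and any answer, a bettor and its representative have the same payoff unless one of the $O(1)$ comparison values falls inside their open interval. This affects an $O(\epsilon')$ fraction of the wealth. For a small enough $\epsilon'=\Theta(\epsilon)$, it therefore suffices to find a point that is $0$-balanced for the representatives.

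Take a minimizer $x$ of the convex function
\[
\Phi(x)=\sum_{B}W(B)\max(0,M_B(x)-\theta_B),
\]
where the sum is over the active representatives. Zero is a subgradient at $x$. So each $B$ can distribute a mass over its leading bets in such a way that, weighted by wealth, $(i,+)$ and $(i,-)$ receive equal totals for every $i$. The mass is $1$ if $M_B>\theta_B$, at most $1$ if $M_B=\theta_B$, and $0$ otherwise. For any answer, $\pay(B)$ is at most the confirmed mass of $B$ minus its unconfirmed mass. Thus $x$ is $0$-balanced.

Minimizing $\Phi$ is a linear program with constraints $z_B\ge0$ and $z_B+x_u\ge a-\theta_B$, for the bets $(u,a)$ of $B$. Its matrix has full column rank, and each row has at most two nonzero entries, both $\pm1$. The inverse of every basis therefore has entries in $\{0,\pm\frac12,\pm1\}$.

Only the right-hand sides are sparse. Dual feasibility of a basis does not depend on them. Primal feasibility depends only on the signs of small integer combinations of them. These signs do not change if we shorten all long gaps between exponents to a suitable polynomial length. Solve the resulting ordinary linear program, and apply its optimal basis to the original right-hand sides.

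Finally, $x^j$ is a half-integer combination of the representatives' numbers and of the coordinates of $x^0,\dots,x^{j-1}$. Each level adds polynomially many exponents and multiplies the coefficients by a polynomial factor. Medians create no new coordinates. Hence all points have polynomial size.
\end{proof}

By scaling, the hidden numbers may also be elements of $X$ times a known power of two.

To implement the oracle for a game, we need an approximate sign test for matrix games with sparse entries. For a power of two $\delta\le1$, put
\[
\varphi(z)=\min(z,(1+\delta)z).
\]
This function is increasing, superadditive and positively homogeneous. We apply it to matrices entrywise. The following test searches for a rescaling of the rows, an idea from linear programming \cite{Chu15,OAI26a}.

\begin{lemma}\label{lem:sign}
Given $\delta$ in binary and a matrix $Z$ with sparse entries, there is a polynomial-time test that accepts if $\Val(\varphi(Z))>0$ and rejects if $\Val(Z)<0$.
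\end{lemma}
\begin{proof}
Let $Y=\varphi(Z)$ have $m$ rows. Reject if it has a zero column. Put $\eta=\delta/(32m)$. For $w\in\R^m$, let $Y^w$ be obtained by multiplying row $a$ by $2^{w_a}$ and then scaling each column to $\ell_1$-norm $1$. Define
\[
T_a(w)=w_a+\log_2\max\{z_a:z\in[0,1]^m,\ z^TY^w\ge-\eta\one^T\}.
\]
Equivalently, $2^{T_a(w)}$ is the maximum of $p_a$ subject to $0\le p\le2^w$ and $p^TY\ge-\eta(2^w)^T|Y|$. So $T$ is monotone and commutes with adding constants, and hence it is nonexpansive. Also $\log_2\eta\le T_a(w)-w_a\le0$, because $z=\eta\one$ is feasible.

We can evaluate $T$ to polynomially many bits by rounding $Y^w$ and solving linear programs. Indeed, entrywise errors $\zeta\eta/m$ are dominated by changing $\eta$ by a factor $1\pm\zeta$. By scaling $z$, this changes the maximum by at most the same factor.

If $\Val(Y)>0$, the polyhedron $\{p\ge\one:p^TY\ge0\}$ is nonempty. By Cramer's rule its vertices have coordinates at most $2^H$, for a computable $H$ with polynomially many bits. Choose a power of two $\gamma\le1/(H+1)$ with polynomially many bits. The map $G(w)=(1-\gamma)(T(w)+\one)$ is a monotone $(1-\gamma)$-contraction. Its fixed point satisfies $\|w^*\|\le\gamma^{-1}\log_2(1/\eta)$.

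Apply Proposition~\ref{prop:box}, with $h_u$ a multiple of $\gamma/16$ in $[w^*_u-\frac14-\frac\gamma{16},\,w^*_u-\frac14]$. If $y$ is $t$-good, then $\|G(y)-w^*\|\le t+\frac14-\frac\gamma8$. If also $s_u(x)\ge t$, then $G(y)_u-x_u\ge\gamma/8$. So approximate evaluation of $G$ implements the oracle. We obtain $w$ with $\|w-w^*\|\le1/2$. Estimate each $T_a(w)-w_a$ to within $1/2$, and accept if all estimates are at least $-5/2$.

Suppose $\Val(Y)>0$. Take a vertex $p$ as above, and put $g=\log_2p\in[0,H]^m$. Then $T(g)=g$, so $G(g)\ge g$, and hence $w^*\ge g\ge0$. It follows that $T(w^*)-w^*\ge-\one$. Thus $T(w)-w\ge-2\cdot\one$, and the test accepts.

Conversely, suppose the test accepts. Averaging the $m$ optimal solutions gives $z\ge\one/(8m)$ with $z^TY^w\ge-\eta\one^T$. In any column, let $S_+$ and $-S_-$ be the sums of the positive and of the negative terms of $z^TY^w$. Then $S_++S_-\ge1/(8m)$ and $S_--S_+\le\eta$. If $S_+<S_-/(1+\delta)$, then $S_-\ge1/(16m)$ and $S_--S_+>\delta/(32m)=\eta$, a contradiction. So the positive vector with entries $z_a2^{w_a}$ has nonnegative product with every column of $Z$. Hence $\Val(Z)\ge0$.
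\end{proof}

By Lemma~\ref{lem:gap}, it suffices to approximate the solution $x^*=x^\lambda\in[0,1]^n$ for $\lambda=2^{-2^K}$, with $K$ polynomial. For both kinds of finite games, it satisfies
\[
x_i=\Val\Big(\sum_{v\in V}P_{iv}x_v\Big),\qquad V=\{1,\dots,n,\bot,\top\},\quad x_\bot=0,\quad x_\top=1 .
\]
Here $P_{iv}\ge0$, $\sum_vP_{iv}=J$, and $P_{i\bot}+P_{i\top}\ge\lambda J$. The entries are sparse, up to a common integer denominator of polynomial size.

Let $\epsilon\le1$ be a power of two, and let $\delta$ be the largest power of two at most $\epsilon/(4n+4)$. The next lemma is a robust form of the strict inequalities of Everett \cite{Eve57}. Sparse certificates of a related kind are the basis of \cite{AC26}.

\begin{lemma}\label{lem:cert}
There is $\ell\ge x^*-\epsilon\one$ such that, with $\ell_\bot=0$ and $\ell_\top=1$,
\[
\Val\Big(\sum_vP_{iv}\,\varphi(\ell_v-\ell_i)\Big)>0\qquad(1\le i\le n).
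\]
Each $\ell_i+\epsilon/4$ is a multiple of $\lambda\epsilon/32$ in $[0,1]$ with $O(n\log(1/\delta))$ ones in binary.
\end{lemma}
\begin{proof}
Let $0=z_0<\dots<z_N=1$ be the distinct values $x^*_v$, for $v\in V$. For $1\le j\le N$, choose
\[
\kappa_j\in[(1+\delta)^{2(j-N)-1},(1+\delta)^{2(j-N)}]
\]
so that $g_j=\kappa_j(z_j-z_{j-1})$ has $O(\log(1/\delta))$ significant bits. Put $\kappa_0=(1+\delta)^{-2N}$. Then $\kappa_{j+1}\ge(1+\delta)\kappa_j$ and $1-\epsilon/2\le\kappa_j\le1$.

Put $\ell'_v=g_1+\dots+g_j$ when $x^*_v=z_j$. If $x^*_i=z_j$, the gaps above $z_j$ have been scaled by at least $(1+\delta)\kappa_j$, and those below it by at most $\kappa_j$. Hence
\[
\varphi(\ell'_v-\ell'_i)\ge(1+\delta)\kappa_j\,(x^*_v-x^*_i)\qquad(v\in V).
\]
By the equation for $x_i^*$, the matrix $\sum_vP_{iv}\varphi(\ell'_v-\ell'_i)$ has nonnegative value.

Subtract $\epsilon/4$ from $\ell'_1,\dots,\ell'_n$, and raise $\ell'_\top$ to $1$. Every entry of the matrix increases by at least $\lambda\epsilon/4$. Then round each coordinate down to a multiple of $\lambda\epsilon/32$, which changes each entry by at most $\lambda\epsilon/16$. The resulting vector is $\ell$.
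\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The vector $\one-x^*$ solves the dual game, in which the matrices are transposed and $\bot,\top$ are exchanged. Lemma~\ref{lem:cert} gives $\ell$ for the game and $\bar\ell$ for its dual. Put $h_{(i,+)}=\ell_i$ and $h_{(i,-)}=\bar\ell_i-1$. After scaling, these numbers lie in $X$, with $k$ and $\log E$ polynomial. Every $0$-good point is within $\epsilon$ of $x^*$.

Given $x,y$ and $i$, put $y_\bot=0$ and $y_\top=1$, and form $Z=\sum_vP_{iv}(y_v-x_i)$. Confirm $(i,+)$ if the test of Lemma~\ref{lem:sign} accepts $Z$, and confirm $(i,-)$ otherwise.

To check (\ref{eq:oracle}), let $y$ be $t$-good with $t\ge0$. If $s_{(i,+)}(x)\ge t$, then $y_v-x_i\ge\ell_v-\ell_i$ for all $v\in V$. Therefore
\[
\varphi(Z)\ge\sum_vP_{iv}\,\varphi(\ell_v-\ell_i),
\]
and the test accepts. If $s_{(i,-)}(x)\ge t$, the same argument in the dual game gives $\Val(\varphi(-Z^T))>0$. Then $\Val(Z)<0$, and the test rejects.

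Proposition~\ref{prop:box} now finds a $0$-good point in polynomial time. Take $\epsilon=2^{-b-2}$, choose $K$ so that the perturbation error is at most $\epsilon$, and round the output.
\end{proof}

\section{Lower bounds}

In the \emph{gap problem}, we are given a 1-RCSG, a vertex $u$, and $j\ge1$ in unary. We are promised that $q^*_u=1$ or $q^*_u\le2^{-j}$, and must decide which holds.

\begin{theorem}\label{thm:lower}
There are polynomial-time many-one reductions from PosSLP to the qualitative termination problem for 1-RCSGs, and from the latter to the gap problem, for any polynomially bounded $j$.
\end{theorem}

The first reduction can also be obtained by combining \cite{AC26} with \cite[Section 5]{EY08}; we include a short direct proof. The second uses a chain of critical equations known from lower bounds for Newton's method \cite{EKL10}.

\begin{proof}
We first build an acyclic finite game with sinks of values $0$ and $1$. Say that $z\in[-1,1]$ is \emph{realized} if both $(1+z)/2$ and $(1-z)/2$ are values of vertices. Whenever we add a vertex we also add its complement, using $1-\Val(X)=\Val((J-X)^T)$. So we can realize rational constants, negations and averages.

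Suppose $z,z'$ are realized. Use the matrix in (\ref{eq:prod}), divided by $2$, with $a=(1+z)/2$ and $b=(1+z')/2$. Its entries are convex combinations of available values, and it realizes $-(1-z)(1-z')/4$. Averaging this with the same construction for $-z,-z'$ realizes $-(1+zz')/4$. Negating and averaging with $-1/4$ realizes $zz'/8$.

Represent an integer $N$ by a realized pair $(z,s)$ with $s>0$ and $z=sN$. The integer $1$ is represented by $(1,1)$. A product is represented by $(zz'/8,\,ss'/8)$. A sum or difference is represented by $((zs'\pm z's)/16,\,ss'/16)$. Given a circuit for $N$, we simulate one for $N-1$. This gives a root vertex whose value $v$ satisfies $v\ge1/2$ if and only if $N>0$.

Now, as in \cite{EY08}, replace the sink $0$ by a vertex with value $x^2$, where $x$ is the variable of the root. Averages and $\Val$ commute with nondecreasing affine maps. So the fixed points correspond to the solutions of $x=v+(1-v)x^2$ in $[0,1]$. The least solution is $1$ if and only if $v\ge1/2$. This is the first reduction.

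For the second, let $x_0$ be the variable of a given vertex in any 1-RCSG. By Lemma~\ref{lem:gap}, its value is either $1$ or at most $1-2^{-2^K}$, with $K$ polynomial. Add the equations
\[
x_{i+1}=\tfrac12x_i+\tfrac12x_{i+1}^2\qquad(0\le i<K+j).
\]
In the least fixed point, $1-x_{i+1}=\sqrt{1-x_i}$. If $x_0=1$, then $x_{K+j}=1$. Otherwise $1-x_{K+j}\ge2^{-2^{-j}}\ge1-2^{-j}$.
\end{proof}

Together with the reductions of \cite{EY08}, this shows that approximating 1-RCSG values to within any constant less than $1/2$ is square-root-sum-hard. It is also as hard as the exact quantitative problem for finite CSGs.

\begin{corollary}
For every $i\ge1$, the following are equivalent: PosSLP is in $\Sigma^p_i$; the gap problem is in $\Sigma^p_i$; the qualitative problem is in $\Sigma^p_i$; the quantitative problem is in $\Sigma^p_i\cap\Pi^p_i$.
\end{corollary}
\begin{proof}
Each statement implies the preceding one, by Theorem~\ref{thm:lower} or as a special case. PosSLP reduces to its complement, since $N>0$ if and only if $1-N\le0$. So the first statement gives $\Pos\in\Sigma^p_i\cap\Pi^p_i$, and then $\NP^{\Pos}\subseteq\Sigma^p_i$. Now apply Theorem~\ref{thm:main}.
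\end{proof}

\section{Conclusions}

The qualitative, quantitative and approximate termination problems for 1-RCSGs are all PosSLP-hard, and all reduce to PosSLP in nondeterministic polynomial time. In particular, neither decision problem is NP-hard unless $\NP\subseteq\coNP^{\Pos}$. Without recursion, approximation is in polynomial time, although the exponent of our algorithm is very large.

The main remaining question is whether the exact problems are in $\mathrm P^{\Pos}$, which would make them polynomial-time equivalent to PosSLP. We have not proved this. The circuits of Theorem~\ref{thm:short} depend on the supports and leading digits of exactly optimal strategies, and Theorem~\ref{thm:finite} does not find these even for finite games.

\end{document}
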